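\documentclass[10pt]{article}
\usepackage{amsmath, amssymb, amsthm, enumitem}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{corollary}{Corollary}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{remark}{Remark}[section]
\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Hy}{\mathbb{H}}
\newcommand{\E}{\mathcal{E}}

\title{Prescribing scalar curvature on spheres: an arithmetic obstruction}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent The Nirenberg problem asks which functions on the round sphere are scalar curvatures of conformal metrics. We show that in every dimension $n\geq 3$ the answer involves arithmetic. We construct families of rational Morse functions, uniformly close to a constant and with only two critical points, which asymptotically are scalar curvatures if and only if certain real parameters are integers. Hence no o-minimal criterion characterizes solvability, even generically, and Hilbert's tenth problem reduces to the Nirenberg problem with parameters. For a fixed generic perturbation of a constant and $n\geq5$ we obtain instead a necessary and sufficient condition. No bound on the energy is assumed.
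\end{abstract}

\tableofcontents

\section{Introduction}

Let $(S^n,g_0)$, $n\geq3$, be the unit sphere of $\R^{n+1}$ and set
$$a=\frac{n-2}{2},\qquad p=\frac{n+2}{n-2},\qquad c_0=\frac{4}{n(n-2)}.$$
The metric $u^{\frac4{n-2}}g_0$ has scalar curvature $n(n-1)K$ exactly when
\begin{equation}\label{eq}
Lu=Ku^p,\quad u>0,\qquad\text{where }\; L=-c_0\Delta_{g_0}+1 .
\end{equation}
We call a smooth function $K$ {\em realizable} if \eqref{eq} has a solution. The Nirenberg problem is to characterize these functions.

The first obstruction is due to Kazdan and Warner \cite{KW}. In the form given in \cite{BE} it states that
\begin{equation}\label{kw}
\int_{S^n}X(K)\,u^{p+1}\,d\mu_{g_0}=0
\end{equation}
for every conformal Killing field $X$, so that $X(K)$ changes sign unless it vanishes identically. Further non-existence results, for rotationally symmetric $K$, are in \cite{ChLi}, \cite{Bi}.

Sufficient conditions were found under symmetry assumptions in \cite{ES}, and by Bahri and Coron \cite{BC} for positive Morse functions on $S^3$ with
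\begin{equation}\label{nd}
\Delta K\neq0\quad\text{ at every critical point of } K.
\end{equation}
Their condition is a signed count of the critical points with negative Laplacian, see also \cite{SZ}. On $S^4$ the count involves the eigenvalues of finitely many matrices \cite{BCCH}, \cite{Li}, and it extends to all dimensions under flatness assumptions \cite{Li}. For $K$ close to a constant, solutions are produced in \cite{CY}, \cite{AGP} from the critical points of $\Gamma_K$, the harmonic extension of $K$ to hyperbolic space, cf. \eqref{Gamma}.

For Morse functions and $n\geq5$, Malchiodi and Mayer \cite{MM1}, \cite{MM2} classified the subcritical blow-ups of bounded energy and zero weak limit by the sets of critical points with negative Laplacian. They deduced in Theorem 1 (ii) of \cite{MM3} that a positive Morse function satisfying \eqref{nd} is realizable if it has at least two such points and $\max K/\min K\leq(3/2)^{\frac1{n-2}}$. They also constructed non-realizable functions with only one such point. Solutions of arbitrarily large energy were found in \cite{CL2}, \cite{WY}, and we refer to \cite{ABE}, \cite{LNW} for recent work on multi-bubble solutions.

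The criteria above are finite in nature. They involve signs, critical points, pinching constants and a few integrals, and one may hope to refine them into a necessary and sufficient condition.

\medskip

In this paper we show that this is impossible, already for rational functions of bounded degree. We write $x\in\R^n$ for the stereographic coordinate and $\N=\{1,2,\dots\}$.

\begin{thm}\label{t:main}
Let $n\geq3$ and $m\geq1$. There exist a rational function $f$ without poles on $S^n$, real numbers $b_1,\dots,b_m$ and $C\in\N$ with the following property. For $\lambda\in[1,\infty)^m$ and $s\geq C$
\begin{equation}\label{family}
K_{\lambda,s}=1+e^{-as}\Big(f+\sum_{i=1}^m\frac{|x|^2}{|x|^2+e^{2t_i}}\Big),
\qquad t_i=\sum_{l=1}^{i}\lambda_l(s+b_l),
\end{equation}
is a positive Morse function with exactly two critical points, and
\begin{enumerate}[label=(\roman*)]
\item if $\lambda\in\N^m$ and $s$ is large, depending on $\lambda$, then all smooth functions in a $C^0$-neighbourhood of $K_{\lambda,s}$ are realizable;
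\item if $\operatorname{dist}(\lambda,\N^m)>C|\lambda|/s$, then no function in some $C^2$-neighbourhood of $K_{\lambda,s}$ is realizable;
\item every solution of \eqref{eq} with $K=K_{\lambda,s}$ has $\int u^{p+1}d\mu_{g_0}\geq|\lambda|/C$.
\end{enumerate}
In particular, for fixed $\lambda$ and all large $s$,
$$K_{\lambda,s}\text{ is realizable}\quad\Longleftrightarrow\quad\lambda_1,\dots,\lambda_m\text{ are integers}.$$
\end{thm}

Let $\mathcal P_d$ be the set of pairs $(P,Q)$ of polynomials on $\R^{n+1}$ of degree at most $d$ which are positive on $S^n$. Call a subset of $\mathcal P_d$ {\em tame} if it is definable in some o-minimal expansion of the real field, cf. \cite{vdD}. By \cite{CLR}, \cite{DM} this covers every condition on $K=P/Q$ that can be written with finitely many quantifiers over real variables, using derivatives of $K$, parametric integrals such as $\Gamma_K$, algebraic operations, exponentials and logarithms. The sign condition from \eqref{kw}, the index counts and the pinching conditions are examples.

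\begin{corollary}\label{c:tame}
For every $n\geq3$ there is $d$ such that $\{(P,Q)\in\mathcal P_d\mid P/Q\text{ is realizable}\}$ is not tame. Moreover its symmetric difference with any tame set has non-empty interior.
\end{corollary}

\begin{corollary}\label{c:h10}
There is $m$ such that, for every $n\geq 3$, no algorithm decides whether a given set of parameters $(\lambda,s)$, described by polynomial equations and inequalities with integer coefficients, contains a point at which $K_{\lambda,s}$ is realizable.
\end{corollary}

The obstruction comes from the interplay between the amplitude of $K-1$ and its length scales. If the shape is fixed and only the amplitude tends to zero, the same analysis completes the existence results of \cite{CY}, \cite{MM3} to a characterization.

\begin{thm}\label{t:pert}
Let $n\geq5$ and let $f$ be a Morse function on $S^n$ satisfying \eqref{nd}, such that all critical points of $\Gamma_f$ are non-degenerate. Then for all small $\epsilon>0$ the function $1+\epsilon f$ is realizable if and only if $\Gamma_f$ has a critical point or $f$ has at least two critical points with negative Laplacian.
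\end{thm}

\begin{remark}
\begin{enumerate}[label=(\roman*)]
\item All functions in \eqref{family} have the same Morse complex and the same signs of the Laplacian at their critical points. Criteria based on these data cannot separate them.
\item By (i) and (iii) there are arbitrarily pinched Morse functions which are realizable, but only with arbitrarily large volume.
\item The family \eqref{family} is not bounded in $C^2$. We make no claim about polynomials of bounded degree or about $n=2$. Corollary \ref{c:h10} concerns sets of parameters, not a single function.
\end{enumerate}
\end{remark}

The solutions in Theorem \ref{t:main} are chains of nearly round spheres joined by thin necks. As in Schoen's construction \cite{Sc}, each neck carries a tension, namely its Pohozaev invariant, and the tension determines the length of the neck. We design $f$ so that the first sphere must lie in a compact set of positions, where it creates a tension of order $e^{-as}$. Necks with this tension have length $s+O(1)$. Each fraction in \eqref{family} is a step which can absorb part of the tension, but only if a sphere sits on it, and all $m$ steps are needed. So the distances between the steps must be close to integer multiples of $s$.

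The main task is to prove that every solution has this form. Blow-up at regular points of $K$ was excluded in \cite{CL1} by moving planes. Here $K$ degenerates, and we use instead an $L^1$ argument based on the convexity of $u^p$, which needs no information on the other bubbles, see Lemma \ref{l:balance}. The construction of $f$ uses the fact that smoothing a function can create critical points, which is known for the heat equation, cf. \cite{Da}.

\medskip

Section \ref{s:prel} fixes the notation and recalls the known results we need. In Section \ref{s:ex} we choose $f$ and $b_i$ and prove existence for integer $\lambda$. Section \ref{s:obs} contains the analysis of arbitrary solutions and the remaining proofs. The function from which $f$ is obtained is constructed in the Appendix.

\section{Preliminaries}\label{s:prel}

By conformal covariance we may write \eqref{eq} on $\R^n$ as $-c_0\Delta u=Ku^p$. On the cylinder $\R\times S^{n-1}$, with $t=\log|x|$ and $v=|x|^au$, it becomes
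$$c_0(-v_{tt}-\Delta_{S^{n-1}}v+a^2v)=Kv^p.$$
Solutions of \eqref{eq} are always understood to be smooth on $S^n$, so $v$ and $\nabla v$ decay like $e^{-a|t|}$. Multiplying by $v_t$ gives Pohozaev's identity for the {\em tension}
\begin{equation}\label{poh}
\begin{split}
T(t):=&-\frac1{|S^n|}\int_{(-\infty,t)\times S^{n-1}}K_t\,v^{p+1}\\
=&\;\frac{p+1}{|S^n|}\int_{\{t\}\times S^{n-1}}\Big(\frac{c_0}2\big(a^2v^2+|\nabla_{S^{n-1}}v|^2-v_t^2\big)-\frac{Kv^{p+1}}{p+1}\Big).
\end{split}
\end{equation}
In particular $T(+\infty)=0$.

For $\xi=(z,\mu)\in\Hy=\R^n\times(0,\infty)$ define
$$U_\xi(x)=\Big(\frac{2\mu}{\mu^2+|x-z|^2}\Big)^a,\qquad
\pi_\xi(x)=\frac{\big(2\mu(x-z),\,|x-z|^2-\mu^2\big)}{|x-z|^2+\mu^2}\in S^n .$$
If $u$ solves the equation on $\R^n$, then $(u/U_\xi)\circ\pi_\xi^{-1}$ solves it on $S^n$ with curvature $K\circ\pi_\xi^{-1}$. Moreover $\mu\nabla_\xi U_\xi=a\,\pi_\xi U_\xi$.

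By Section 8 of \cite{CGS}, a positive solution of $-c_0\Delta u=u^p$ on $\R^n\setminus\{0\}$ is one of the $U_\xi$ if the singularity is removable, and is radial otherwise. A positive radial solution for which the second line of \eqref{poh} vanishes is a translate of $v=(\cosh t)^{-a}$. Hence every positive solution on $\R^n\setminus\{0\}$ for which that line vanishes is one of the $U_\xi$.

Let $\nu$ be the probability measure $|S^n|^{-1}U_{(0,1)}^{p+1}dx$. Since $n\geq3$, both $|x|^2$ and $|x|^{-2}$ belong to $L^1(\nu)$. For $g\in L^1(\nu)$ set
\begin{equation}\label{Gamma}
\Gamma_g(\xi)=\frac1{|S^n|}\int_{\R^n}g\,U_\xi^{p+1}dx=\int g(z+\mu x)\,d\nu(x).
\end{equation}
With $y$ the position vector on $S^n$ we have
\begin{equation}\label{dGamma}
\mu\nabla\Gamma_g(\xi)=\frac n{|S^n|}\int_{S^n}y\;g\circ\pi_\xi^{-1},
\qquad
z\cdot\nabla_z\Gamma_g+\mu\,\partial_\mu\Gamma_g=\Gamma_{x\cdot\nabla g},
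\end{equation}
the latter whenever $|x\cdot\nabla g|\leq C(|x|^2+|x|^{-2})$.

\medskip

\noindent{\bf Notation.} We put
$$\sigma_g=-\mu\,\partial_\mu\Gamma_g,\qquad \Sigma_g=\{\xi\in\Hy\mid\nabla_z\Gamma_g(\xi)=0,\ \sigma_g(\xi)\geq0\},$$
so that $\sigma_g=-\Gamma_{x\cdot\nabla g}$ on $\Sigma_g$. We also write $\xi^*=(z^*,\mu^*)=\xi/|\xi|^2$ and
\begin{equation}\label{defh}
h(x)=\frac{|x|^2}{1+|x|^2},\qquad G(\zeta,\theta)=\Gamma_h(e^\theta\zeta,e^\theta),\qquad
\phi(\theta)=\partial_\theta G(0,\theta)=\Gamma_{x\cdot\nabla h}(0,e^\theta).
\end{equation}
As $x\cdot\nabla h=\frac12(\cosh t)^{-2}$, the function $\phi$ is positive and tends to zero at $\pm\infty$. In proofs, $c$ and $C$ denote positive constants that may change from line to line.

\begin{lemma}\label{l:h}
There holds $\Gamma_h(\xi)+\Gamma_h(\xi^*)=1$, and $z\cdot\nabla_z\Gamma_h>0$ for $z\neq0$. Moreover
$$G(\zeta,\theta)=G(0,\theta)+A(\theta)|\zeta|^2+O(|\zeta|^4)\quad\text{ with }\quad 0<A<\phi .$$
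\end{lemma}

\begin{proof}
The inversion in the unit sphere maps $h$ to $1-h$ and $U_\xi^{p+1}dx$ to $U_{\xi^*}^{p+1}dx$, which gives the identity. The function $z\cdot\nabla h$ is odd under reflection in $z^\perp$, and positive on the side where $U_\xi$ is larger, which gives the inequality. Next, $A(\theta)$ is a positive multiple of $-\int\nabla h\cdot\nabla U^{p+1}_{(0,e^\theta)}>0$. Finally the identity reads
$$G(\zeta,\theta)+G\big(\zeta,-\theta-\log(1+|\zeta|^2)\big)=1 .$$
Expanding in $\zeta$ shows that $\phi$ is even and $A(\theta)+A(-\theta)=\phi(\theta)$.
\end{proof}

The next lemma is proved in the Appendix.

\begin{lemma}\label{l:f}
For every $\delta\in(0,1)$ there is a polynomial $f_0$ on $S^n$ with the following properties. Its only critical points are a non-degenerate minimum at $x=0$ and a non-degenerate maximum at $x=\infty$. There is $\xi_*\in\Sigma_{f_0}$ such that $\nabla_z^2\Gamma_{f_0}(\xi_*)$ is invertible and
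$$\sigma_{f_0}\geq(1-\delta)\,\sigma_{f_0}(\xi_*)>0\quad\text{ on }\;\Sigma_{f_0}.$$
\end{lemma}

We finally recall the finite-dimensional reduction for a fixed number of bubbles, see \cite{Ba}, \cite{Re} and the Appendix of \cite{MM2}. On $D^{1,2}(\R^n)$ let
$$\|u\|^2=c_0\int|\nabla u|^2,\qquad I(u)=\frac12\|u\|^2-\frac1{p+1}\int Ku_+^{p+1}.$$
Non-zero critical points of $I$ solve \eqref{eq}, by the maximum principle and \cite{Tr}. For $U_l=U_{\xi_l}$, $l=0,\dots,N$, put $W=\sum_l U_l$ and
$$\E_{l,l'}=\Big(\frac{\mu_l\mu_{l'}}{\mu_l^2+\mu_{l'}^2+|z_l-z_{l'}|^2}\Big)^a\quad\text{ for }\;l\neq l'.$$
There is a constant $B>0$ such that, as $\E_{l,l'}\to0$,
\begin{equation}\label{inter}
\frac{p+1}{|S^n|}\int U_{l'}^pU_l=B\E_{l,l'}+o(\E_{l,l'}),\qquad
\int U_l^{p+1-\beta}U_{l'}^\beta=O(\E_{l,l'}^\beta)\quad\text{for }\;1\leq\beta<\tfrac n{n-2}.
\end{equation}
The first expansion persists, with the same error, after applying $\mu_l\nabla_{\xi_l}$.

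Suppose that $\|K-1\|_\infty$ and all $\E_{l,l'}$ are small, and let $H$ be the orthogonal complement of all the $\nabla_{\xi_l}U_l$. Then $I''(W)$ is uniformly invertible on $H$. Consequently there is $w\in H$, continuous in $(\xi_l)_l$, with
\begin{equation}\label{red}
I'(W+w)=0\;\text{ on }H,\qquad\|w\|\leq C\|I'(W)\| .
\end{equation}

\section{Existence of solutions}\label{s:ex}

Take $f_0$ from Lemma \ref{l:f} with $\delta=\frac1{2m}$, and a number $\vartheta$ with
\begin{equation}\label{theta}
(m-\tfrac12)\,\phi(\vartheta)>(m-1)\max\phi ,
\end{equation}
to be fixed in Lemma \ref{l:nondeg}. Let $f$ be a positive multiple of a dilate of $f_0$, normalized so that the distinguished point becomes $\xi_*=(z_*,e^\vartheta)$ and $\sigma_f(\xi_*)=m\phi(\vartheta)$. Then $f$ is rational without poles on $S^n$, and
\begin{equation}\label{sigma}
\sigma_f>(m-1)\max\phi\quad\text{ on }\;\Sigma_f .
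\end{equation}
Define $b_i$ by
\begin{equation}\label{bi}
aBe^{-ab_i}=(m-i+1)\,\phi(\vartheta).
\end{equation}

Given $k\in\N^m$, let $N_i=k_1+\dots+k_i$, $N_0=0$ and $N=N_m$. For $N_{i-1}<l\leq N_i$ put $T_l=(m-i+1)\phi(\vartheta)$. Consider the function of $z_0,\zeta_1,\dots,\zeta_N\in\R^n$ and $\theta_0,\dots,\theta_N\in\R$ given by
$$\Phi_k=\Gamma_f(z_0,e^{\theta_0})+\sum_{i=1}^mG(\zeta_{N_i},\theta_{N_i})
+\frac1a\sum_{l=1}^NT_l\,\frac{e^{-a(\theta_l-\theta_{l-1})}}{(1+|\zeta_l|^2)^a}.$$

\begin{lemma}\label{l:nondeg}
One can choose $\vartheta$ so that for every $k\in\N^m$ the point $z_0=z_*$, $\zeta_l=0$, $\theta_l=\vartheta$ is a non-degenerate critical point of $\Phi_k$.
\end{lemma}

\begin{proof}
At this point the derivatives in $z_0$ and $\zeta_l$ vanish, and $\partial_{\theta_0}\Phi_k=-\sigma_f(\xi_*)+T_1=0$. Set $T_{N+1}=0$. For $l\geq1$ the derivative in $\theta_l$ is $T_{l+1}-T_l$, plus $\phi(\vartheta)$ if $l$ is one of the $N_i$. So it vanishes too.

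Since $\Phi_k$ is even in each $\zeta_l$, these variables split off in the Hessian. Their blocks are $-2T_l\,\mathrm{Id}$ or $2(A(\vartheta)-T_l)\,\mathrm{Id}$, which are negative by Lemma \ref{l:h}. The $z_0$-block is invertible. After eliminating it and dividing by $\phi(\vartheta)$ we are left with the quadratic form
$$\kappa_0X_0^2+\kappa\sum_{i=1}^mX_{N_i}^2+a\sum_{i=1}^m(m-i+1)\sum_{N_{i-1}<l\leq N_i}(X_l-X_{l-1})^2,
\qquad\kappa=\frac{\phi'(\vartheta)}{\phi(\vartheta)} .$$
By the normalization of $f$, the number $\kappa_0$ depends only on $f_0$ and $m$. If $\kappa_0\neq0$ the form is non-degenerate for $\kappa=0$, and if $\kappa_0=0$ it is positive definite for $\kappa>0$. So its determinant is a non-zero polynomial in $\kappa$, and only countably many values of $\kappa$ are excluded as $k$ ranges over $\N^m$.

Let $J$ be the component of the open set \eqref{theta} containing a maximum point of $\phi$. On $J$ the continuous function $\phi'/\phi$ vanishes somewhere but not identically. Hence it takes a value that is not excluded.
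\end{proof}

From now on $\vartheta$, $f$ and the $b_i$ are fixed. We write $\epsilon=e^{-as}$.

\begin{proposition}\label{p:ex}
Let $k\in\N^m$. If $s$ is large, every smooth $K$ with $\|K-K_{k,s}\|_\infty\leq\epsilon^2$ is realizable.
\end{proposition}

\begin{proof}
Let $\tau_0=0$ and $\tau_l=\tau_{l-1}+s+b_i$ for $N_{i-1}<l\leq N_i$, so that $\tau_{N_i}=t_i$. Take bubbles with $\mu_l=e^{\tau_l+\theta_l}$, and with $z_l=\mu_l\zeta_l$ for $l\geq1$. The variables $(z_0,\zeta,\theta)$ range over a small closed ball around the point of Lemma \ref{l:nondeg}. By \eqref{bi}, in the $C^1$ sense on this ball,
$$B\E_{l-1,l}=\frac{\epsilon T_l}a\,\frac{e^{-a(\theta_l-\theta_{l-1})}}{(1+|\zeta_l|^2)^a}+o(\epsilon),
\qquad\E_{l,l'}=O(\epsilon^2)\;\text{ for }|l-l'|\geq2 .$$
The functions $(K(e^{\tau_l}\,\cdot)-1)/\epsilon$ converge boundedly on $\R^n\setminus\{0\}$. Up to an additive constant the limit is $f$ if $l=0$, it is $h$ if $l\in\{N_1,\dots,N_m\}$, and it is zero otherwise. Thus for every partial derivative $\partial$ in $(z_0,\zeta,\theta)$
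\begin{equation}\label{limitPhi}
\partial\Big(\sum_l\Gamma_K(\xi_l)+B\sum_{l<l'}\E_{l,l'}\Big)=\epsilon\,\partial\Phi_k+o(\epsilon).
\end{equation}

Let $r(x)$ be the second largest of the numbers $U_l(x)$, and $q=\frac{2n}{n+2}$. By \eqref{inter}
$$\int(W^{p-1}r)^q\leq\int W^pr=O(\epsilon).$$
Since $0\leq W^p-\sum_l U_l^p\leq CW^{p-1}r$, the correction in \eqref{red} satisfies $\|w\|^2\leq C\epsilon^{2/q}=o(\epsilon)$.

Let $u=W+w$. Each $\partial$ acts on a single bubble $U_l$. The function $Z=\partial U_l$ satisfies $|Z|\leq CU_l$, $-c_0\Delta Z=pU_l^{p-1}Z$ and $\int U_l^pZ=0$. Hence
$$-I'(u)Z=\int\mathcal N(u)Z+\int(K-1)u_+^pZ,\qquad\mathcal N(u)=u_+^p-U_l^p-pU_l^{p-1}(u-U_l).$$
As $K-1=O(\epsilon)$ and $\int|u_+^p-U_l^p|U_l\to0$, the last integral equals $\frac{|S^n|}{p+1}\partial\Gamma_K(\xi_l)+o(\epsilon)$. Let $\beta=\frac{n-1}{n-2}$, so that $\beta\leq\min\{2,p\}$. Distinguishing whether or not $U_l$ is the largest bubble at the given point, we find
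\begin{align*}
\Big|\mathcal N(W)-\sum_{l'\neq l}U_{l'}^p\Big|\,U_l&\leq CW^{p+1-\beta}r^\beta,\\
|\mathcal N(u)-\mathcal N(W)|\,U_l&\leq C\big(W^{p-1}r|w|+W^{p-1}w^2+|w|^{p+1}\big).
\end{align*}
Both right-hand sides have integral $o(\epsilon)$, by \eqref{inter} and H\"older's inequality. From \eqref{inter} and \eqref{limitPhi} we conclude that, uniformly on the ball,
\begin{equation}\label{grad}
-I'(W+w)\,\partial W=\frac{|S^n|}{p+1}\,\epsilon\,\partial\Phi_k+o(\epsilon).
\end{equation}
By Lemma \ref{l:nondeg} and the Brouwer degree, all the left-hand sides vanish at some point of the ball. In view of \eqref{red}, the corresponding $W+w$ is a non-zero critical point of $I$.
\end{proof}

\section{The obstruction}\label{s:obs}

We now study arbitrary solutions. The basic tool is the following balancing law for a single bubble.

\begin{lemma}\label{l:balance}
Let $u_j$ solve \eqref{eq}, written on $\R^n$, with curvatures $K_j\to1$ uniformly. Suppose that
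$$\frac{K_j-\gamma_j}{\delta_j}\longrightarrow g\quad\text{ in }L^1(\nu)$$
for some numbers $\gamma_j\to1$ and $0<\delta_j\to0$.
\begin{enumerate}[label=(\roman*)]
\item If $u_j\to U_\xi$ locally uniformly on $\R^n$, then $\xi\in\Sigma_g$.
\item If $u_j\to U_\xi$ locally uniformly on $\R^n\setminus\{0\}$ and $g=h$, then $z=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Multiplying $K_j$ and $u_j$ by constants we may assume $\gamma_j=1$. In case (i) let $S=\{\pi_\xi(\infty)\}$. In case (ii) suppose $z\neq0$ and let $S=\{\pi_\xi(0),\pi_\xi(\infty)\}$. These two points are not antipodal, so in both cases the convex hull of $S$ does not contain the origin.

The functions $\tilde u_j=(u_j/U_\xi)\circ\pi_\xi^{-1}$ tend to $1$ locally uniformly on $S^n\setminus S$. The Green function of $L$ has a positive lower bound, so $\int\tilde u_j^p\leq C\min\tilde u_j\leq C$, and therefore $\tilde u_j\to1$ in $L^1(S^n)$. Thus $\xi'\mapsto\int u_jU_{\xi'}^p$ converges locally uniformly to $\xi'\mapsto\int U_\xi U_{\xi'}^p$. By H\"older's inequality the limit has a strict maximum at $\xi$, so the former functions have critical points $\xi_j\to\xi$. Write
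$$1+w_j=(u_j/U_{\xi_j})\circ\pi_{\xi_j}^{-1},\qquad\tilde K_j=K_j\circ\pi_{\xi_j}^{-1},\qquad\tilde g=g\circ\pi_\xi^{-1}.$$
Then $\int_{S^n}y\,w_j=0$. We still have $w_j\to0$ locally uniformly off $S$, and $(\tilde K_j-1)/\delta_j\to\tilde g$ in $L^1$. By convexity
$$\mathcal N_j=(1+w_j)^p-1-pw_j\geq0,$$
and the equation reads
\begin{equation}\label{lin}
(L-p)w_j=\mathcal N_j+(\tilde K_j-1)(1+pw_j+\mathcal N_j).
\end{equation}

The kernel of $L-p$ is spanned by the components of $y$. On its orthogonal complement $(L-p)^{-1}$ is bounded in $L^\infty$, hence by duality in $L^1$. Let $M_j=\|\mathcal N_j\|_{L^1}+\delta_j$. Absorbing the term $(\tilde K_j-1)pw_j$ we obtain $\|w_j\|_{L^1}\leq CM_j$. Away from $S$ we have $\mathcal N_j\leq Cw_j^2=o(|w_j|)$. So along a subsequence $\mathcal N_j/M_j$ converges to a measure with masses $m_y\geq0$ at the points $y\in S$, and $\delta_j/M_j\to d=1-\sum_y m_y$. Testing \eqref{lin} with $y$ and dividing by $M_j$ gives
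$$\sum_{y\in S}m_y\,y+d\int_{S^n}y\,\tilde g=0 .$$
As the convex hull of $S$ misses the origin, $d>0$. By \eqref{dGamma}, $-\mu\nabla\Gamma_g(\xi)$ is then a non-negative combination of the points of $S$. Since $\pi_\xi(\infty)=e_{n+1}$, this proves (i).

For (ii) note that $\pi_\xi(\infty)=\mu\nabla\log\mu$ and $\pi_\xi(0)=\mu\nabla\log\mu^*$. Hence, for some $m_0,m_\infty\geq0$, the point $\xi$ is critical for
$$\Gamma_h(\xi)+m_0\log\mu^*+m_\infty\log\mu=1-\Gamma_h(\xi^*)+(m_0+m_\infty)\log\mu^*-m_\infty\log|\xi^*|^2 .$$
By Lemma \ref{l:h}, applying $z^*\cdot\nabla_{z^*}$ to the right-hand side gives a negative number. This is a contradiction.
\end{proof}

We consider solutions $u_j$, $v_j=|x|^au_j$, with curvatures $K_j$ of one of the following two types.
\begin{enumerate}[label=(\Alph*)]
\item $K_j=K_{\lambda_j,s_j}+\epsilon_jE_j$, where $\epsilon_j=e^{-as_j}\to0$, the $\lambda_j\in[1,\infty)^m$ are arbitrary, and $|E_j|+e^{2|t|}|\nabla E_j|\leq1/j$ on the cylinder.
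\item $K_j=1+\epsilon_jf$ with $0<\epsilon_j\to0$. In this case $f$ is any Morse function with a minimum at $0$, a maximum at $\infty$ and $\Delta f>0$ at all its critical points in $\R^n$, and we set $m=0$.
\end{enumerate}
We put $t_0=0$, suppress the dependence of $t_i$ on $j$, and pass to subsequences without further notice.

\begin{proposition}\label{p:bound}
In both cases $v_j$ is uniformly bounded, and $u_j\to U_\xi$ locally uniformly on $\R^n$ for some $\xi\in\Sigma_f$.
\end{proposition}

\begin{proof}
{\bf Limits of the curvature.} Let $\omega_j(t)=\sum_{i=0}^me^{-2|t-t_i|}$. On the cylinder
\begin{equation}\label{omega}
|\nabla K_j|\leq C\epsilon_j\omega_j,\qquad\text{ and }\qquad\partial_tK_j\geq c\,\epsilon_j\omega_j\;\text{ for }|t|\geq C .
\end{equation}
The upper bound also holds for second derivatives if $E_j$ is left out. Given $\rho_j>0$ set
$$g_j(x)=\frac{K_j(\rho_jx)-K_j(\rho_je_1)}{\epsilon_j\,\omega_j(\log\rho_j)} .$$
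Since $\omega_j(t+t')\leq e^{2|t'|}\omega_j(t)$, we have
\begin{equation}\label{dom}
|g_j|+|x||\nabla g_j|\leq C(|x|^2+|x|^{-2}),
\end{equation}
and $g_j\to g$ in $C^1_{loc}(\R^n\setminus\{0\})$ and in $L^1(\nu)$. If $|\log\rho_j|\to\infty$, then $x\cdot\nabla g>0$ by \eqref{omega}. If $\rho_j\to\rho\in(0,\infty)$, then $g$ is a positive multiple of $f(\rho\,\cdot)$ plus a constant.

\medskip

\noindent{\bf The upper bound.} Suppose $v_j(z_j)=\max v_j\to\infty$, and define $\mu_j$ by $u_j(z_j)=(2/\mu_j)^a$. Then $\tilde\mu_j=\mu_j/|z_j|\to0$. The rescaled solutions $\mu_j^au_j(z_j+\mu_j\,\cdot)$ converge locally uniformly on $\R^n$ to an entire solution with maximum $2^a$ at the origin, that is to $U_{(0,1)}$. Take $\rho_j=|z_j|$ and $\hat z_j=z_j/\rho_j\to\hat z$. Then
$$\tilde\mu_j^{-1}\big(g_j(\hat z_j+\tilde\mu_jx)-g_j(\hat z_j)\big)\longrightarrow\nabla g(\hat z)\cdot x\quad\text{ in }L^1(\nu).$$
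Indeed dominated convergence applies for $|x|\leq1/(2\tilde\mu_j)$, and by \eqref{dom} the remaining region contributes $O(\tilde\mu_j^{n-1})$. Lemma \ref{l:balance} (i) gives $\nabla g(\hat z)=0$.

This is impossible in case (A). In case (B) it forces $z_j$ to converge to a critical point $z\in\R^n$ of $f$, and $\mu_j\to0$. As $\nabla^2f$ is bounded on $\R^n$,
$$\frac{f(z_j+\mu_jx)-f(z_j)}{\mu_j|\nabla f(z_j)|+\mu_j^2}\longrightarrow b\cdot x+\frac d2\,\nabla^2f(z)(x,x)\quad\text{ in }L^1(\nu),$$
where $d\geq0$ and $|b|+d=1$. Lemma \ref{l:balance} (i) gives $b=0$ and $d\,\Delta f(z)\leq0$, a contradiction. Hence $v_j\leq C$.

\medskip

\noindent{\bf The first bubble.} Now let $z_j$ be a maximum point of $u_j$ on $\R^n$, and define $\mu_j$ as before. The bound on $v_j$ gives $z_j/\mu_j\to\zeta\in\R^n$, and $\mu_j^au_j(\mu_j\,\cdot)\to U_{(\zeta,1)}$ locally uniformly on $\R^n$. Take $\rho_j=\mu_j$. By Lemma \ref{l:balance} (i) we have $(\zeta,1)\in\Sigma_g$, so $\Gamma_{x\cdot\nabla g}(\zeta,1)\leq0$. This excludes $|\log\mu_j|\to\infty$. Hence $(z_j,\mu_j)$ converges to a point of $\Sigma_f$.
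\end{proof}

\begin{proposition}\label{p:res}
In case (A) there are $k_j\in\N^m$ and $C$ such that, along a subsequence,
$$|\lambda_j-k_j|\leq C|\lambda_j|/s_j\qquad\text{ and }\qquad\int v_j^{p+1}\geq|\lambda_j|/C .$$
\end{proposition}

\begin{proof}
Let $T_j$ be the tension \eqref{poh} of $v_j$, and $\bar v_j(t)$ the average of $v_j(t,\cdot)$. By Proposition \ref{p:bound} and Harnack's inequality $v_j$ is comparable to $\bar v_j$. By \eqref{omega} we have $|T_j|\leq C\epsilon_j$. Thus every sequence of translates of $v_j$ subconverges in $C^1_{loc}$ to a solution with $K=1$ and zero tension. By Section \ref{s:prel} the limit is $0$ or some $|x|^aU_{(z,\mu)}$. In the latter case $v_j\leq C$ implies $|z|\leq C\mu$, so that
\begin{equation}\label{profile}
C^{-1}e^{-a|t-\log\mu|}\leq|x|^aU_{(z,\mu)}\leq Ce^{-a|t-\log\mu|}
\end{equation}
with a constant independent of the translations.

\medskip

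\noindent{\bf Every step carries a bubble.} Note that $t_i-t_{i-1}\to\infty$. For $i=1,\dots,m$ let $V_i$ be the limit of $v_j(\cdot+t_i)$, and put
$$\alpha_i=\frac1{|S^n|}\int_{\R\times S^{n-1}}\partial_th\;V_i^{p+1}.$$
Up to an additive constant, $(K_j(e^{t_i}\,\cdot)-1)/\epsilon_j$ converges boundedly to $h$. If $V_i\neq0$, Lemma \ref{l:balance} (ii) shows that $V_i=|x|^aU_{(0,e^\theta)}$ for some $\theta$, and then $\alpha_i=\phi(\theta)$. In any case $0\leq\alpha_i\leq\max\phi$.

Let $\xi$ be as in Proposition \ref{p:bound}. From the first line of \eqref{poh}, \eqref{omega} and dominated convergence we get
\begin{equation}\label{tension}
\frac{T_j(t)}{\epsilon_j}\longrightarrow\sigma_f(\xi)-\sum_{l<i}\alpha_l\qquad\text{ as }\;j,\ t-t_{i-1},\ t_i-t\longrightarrow\infty .
\end{equation}
In the same way $T_j(+\infty)=0$ gives $\sigma_f(\xi)=\alpha_1+\dots+\alpha_m$. By \eqref{sigma} no $\alpha_i$ can vanish. Hence all $V_i$ are non-zero and the limits in \eqref{tension} are positive.

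\medskip

\noindent{\bf The necks.} Fix $\eta>0$ small, in particular such that $\bar v_j(t_i)>\eta$ for $i=0,\dots,m$. By \eqref{profile} there are $D$ and $R_j\to\infty$ such that any two points of $\{\bar v_j\geq\eta\}$ have distance at most $D$ or at least $R_j$. So this set splits into finitely many clusters of diameter at most $D$, separated by intervals of length at least $R_j$. We call these intervals necks. On a neck
$$(a^2-C\bar v_j^{p-1})\,\bar v_j\leq\bar v_j''\leq a^2\bar v_j .$$
For $\eta$ small, $\bar v_j$ is therefore strictly convex there. It equals $\eta$ at both ends and has a unique minimum $\varrho=\bar v_j(\hat t)$. Multiplying by $\bar v_j'$ and integrating from $\hat t$ we find
$$(\bar v_j')^2=(\bar v_j^2-\varrho^2)\big(a^2+O(\bar v_j^{p-1})\big).$$
Hence the distance from $\hat t$ to either end is
\begin{equation}\label{length}
\int_\varrho^\eta\frac{1+O(v^{p-1})}{a\sqrt{v^2-\varrho^2}}\,dv=\frac1a\log\frac1\varrho+O(1).
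\end{equation}

Along any sequence of necks it follows that $\varrho\to0$ and that both distances diverge. By Harnack's inequality $v_j(\cdot+\hat t)/\varrho$ subconverges in $C^1_{loc}$ to $|x|^a$ times a positive harmonic function on $\R^n\setminus\{0\}$. Such a harmonic function is a combination of $1$ and $|x|^{2-n}$, so the limit is $\cosh at$. The second line of \eqref{poh} then shows that $T_j(\hat t)/\varrho^2$ tends to a positive dimensional constant.

For necks contained in $[0,t_m]$ we now obtain $C^{-1}\epsilon_j\leq\varrho^2\leq C\epsilon_j$ from \eqref{tension}. By \eqref{length} all these necks have length $s_j+O(1)$, uniformly.

\medskip

\noindent{\bf Conclusion.} Let $k_{j,i}\geq1$ be the number of necks in $[t_{i-1},t_i]$. Since both endpoints belong to clusters,
$$\lambda_{j,i}(s_j+b_i)=t_i-t_{i-1}=k_{j,i}\big(s_j+O(1)\big).$$
This is the first inequality. The second follows because each cluster contributes a fixed positive amount to $\int v_j^{p+1}$.
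\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main}]
Let $s$ be large. By \eqref{omega} we have $\partial_tK_{\lambda,s}>0$ for $|t|\geq C$, while $e^{as}\nabla K_{\lambda,s}$ is close to $\nabla f\neq0$ for $|t|\leq C$. So the poles are the only critical points. They are non-degenerate, as $f$ and all the steps have a non-degenerate minimum at $0$ and a non-degenerate maximum at $\infty$. Part (i) is Proposition \ref{p:ex}.

A function $C^2$-close to $K_{\lambda,s}$ has critical points near the poles. Composing it with a conformal map near the identity we can move them to the poles, without affecting realizability. The result has the form $K_{\lambda,s}+\epsilon E$, with $|E|+e^{2|t|}|\nabla E|$ as small as we wish. Thus if (ii) or (iii) failed with $C=j$ for arbitrarily large $j$, we would obtain a sequence of type (A) contradicting Proposition \ref{p:res}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:pert}]
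If $f$ has two critical points with negative Laplacian, solvability is the result of \cite{MM3} stated in the Introduction. A non-degenerate critical point of $\Gamma_f$ also yields a solution, cf. \cite{CY}, \cite{AGP}. This is the case $N=0$ of \eqref{grad}, with $\Gamma_f$ in place of $\Phi_k$.

Conversely, suppose that the global maximum is the only critical point with negative Laplacian and that $1+\epsilon_jf$ is realizable with $\epsilon_j\to0$. After a conformal transformation we are in case (B). Proposition \ref{p:bound} gives $\xi\in\Sigma_f$, and by dominated convergence $0=T_j(+\infty)/\epsilon_j\to\sigma_f(\xi)$. So $\xi$ is a critical point of $\Gamma_f$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:tame}]
Take $m=1$. For a suitable $d$ the functions
$$1+\epsilon\Big(f+\frac{|x|^2}{|x|^2+R}\Big),$$
with $R>0$ and $\epsilon>0$ small, are represented by pairs $\Pi(\epsilon,R)\in\mathcal P_d$ depending polynomially on $(\epsilon,R)$.

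Suppose that the symmetric difference of a tame set $\mathcal A$ and the set of realizable pairs has empty interior. Let $\mathcal B$ be the interior of the closure of $\mathcal A$, which is definable in the same structure. Then $\mathcal B$ contains every open ball of realizable pairs. It misses every open ball of non-realizable pairs, because a definable set with empty interior is nowhere dense.

Given $N$, apply Theorem \ref{t:main} to $\lambda=1,\frac32,2,\dots,N$ with a common large $s$. It follows that $\{R>0\mid\Pi(e^{-as},R)\in\mathcal B\}$ has at least $N$ connected components. But in an o-minimal structure the number of components in a definable family is bounded, see Chapter 3 of \cite{vdD}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:h10}]
By the solution of Hilbert's tenth problem \cite{Ma}, there is $m$ such that no algorithm decides whether a non-constant $D\in\mathbb Z[\lambda_1,\dots,\lambda_m]$ has a zero in $\N^m$. Let $d$ be the degree of $D$ and $\|D\|$ the sum of the absolute values of its coefficients. With $C$ from Theorem \ref{t:main} consider
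$$\mathcal S_D=\Big\{(\lambda,s)\;\Big|\;\lambda_i\geq1,\quad D(\lambda)=0,\quad s\geq Cd\,\|D\|\big(1+\textstyle\sum_i\lambda_i\big)^d\Big\}.$$
If $D$ has a zero in $\N^m$, then by (i) some $(\lambda,s)\in\mathcal S_D$ gives a realizable function. Conversely, for such a point (ii) provides $k\in\N^m$ with
$$|k-\lambda|<\frac1{d\,\|D\|(1+|\lambda|)^{d-1}}\leq1 .$$
By the mean value theorem $|D(k)|<1$, so $D(k)=0$. Since $\mathcal S_D$ is computable from $D$, the claim follows.
\end{proof}

\section{Appendix: Proof of Lemma \ref{l:f} and list of constants}

We write $x=(x_1,x')$ and call $\{x'=0\}$ the axis. If $F$ is smooth with bounded gradient, then
\begin{equation}\label{ext}
\nabla_z\Gamma_F=\int\nabla F(z+\mu x)\,d\nu(x),\qquad\partial_\mu\Gamma_F=\int x\cdot\nabla F(z+\mu x)\,d\nu(x).
\end{equation}
In particular $\nabla_z\Gamma_F$ extends continuously to $\mu=0$, where it equals $\nabla F$.

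\medskip

\noindent{\bf A model on $\R^n$.} Let $\psi$ be the positive multiple of $(1+|x|^2)^{-a}$ with $\min\partial_1\psi=-1$. This minimum is attained at a point $\bar x$ of the axis, and $\Delta\psi<0$. Since $\nu$ is even and has finite second moments,
$$\Gamma_{\partial_1\psi}(\bar x,r)\leq-1+C_1r^2\quad\text{ for all }r>0.$$
Choose $\chi\in C_c^\infty(\R^n)$, depending only on $(x_1,|x'|)$ and vanishing near the axis, with $\Gamma_{\partial_1\chi}(0,1)=-(C_1+2)$. This is possible because the density of $\nu$ is not constant in $x_1$. For small $r>0$ set
$$g=(1-r^2)\psi+r^3\chi\Big(\frac{x-\bar x}r\Big),\qquad F=x_1+g .$$

On the support of the last term of $g$ we have $\Delta\psi\leq-c$ and $x'\cdot\nabla_{x'}\psi\leq-cr^2$, whereas that term contributes $O(r)$ and $O(r^3)$ respectively. So $\Delta F<0$ everywhere, and $x'\cdot\nabla_{x'}F<0$ off the axis. On the axis $\partial_1F\geq r^2$. Thus $F$ has no critical points. Its spherical means are strictly decreasing, so $\sigma_F>0$ on $\Hy$. On the other hand
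$$\partial_{z_1}\Gamma_F(\bar x,r)\leq1+(1-r^2)(-1+C_1r^2)-(C_1+2)r^2<0 .$$
We have $\nabla_z\Gamma_F\to e_1$ as $|\xi|\to\infty$, and $\nabla_{z'}\Gamma_F=0$ for $z'=0$. Therefore $\Sigma_F=\{\nabla_z\Gamma_F=0\}$ is a non-empty compact subset of $\Hy$.

\medskip

\noindent{\bf Non-degeneracy.} Let $\bar\xi=(\bar z,\bar\mu)$ minimize $\sigma_F$ on $\Sigma_F$. At $\xi=\bar\xi$ the functions $\partial_\mu U_\xi^{p+1}$ and $\Delta_zU_\xi^{p+1}$ are radial about $\bar z$. They are linearly independent, as they decay at different rates. So there is $\chi_1\in C_c^\infty(\R^n)$, radial about $\bar z$, with
$$\nabla\Gamma_{\chi_1}(\bar\xi)=0,\qquad\nabla_z^2\Gamma_{\chi_1}(\bar\xi)=\mathrm{Id}.$$
We add a small non-zero multiple of $\chi_1$ to $g$ and keep the notation. Then $F$ still has no critical points, $\nabla\Gamma_F(\bar\xi)$ is unchanged and $\nabla_z^2\Gamma_F(\bar\xi)$ is invertible. The zeros of $\nabla_z\Gamma_F$ stay close to the former ones, so
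\begin{equation}\label{model}
\sigma_F>(1-\delta)\,\sigma_F(\bar\xi)>0\quad\text{ on the compact set }\;\{\nabla_z\Gamma_F=0\}\subset\Hy .
\end{equation}

\medskip

\noindent{\bf Passing to the sphere.} Let $\chi_2$ be a cut-off function supported in $B_{1/2}(e_1)$ and equal to one near $e_1$. For small $\rho>0$ choose a polynomial $Q_\rho$ on $S^n$ within distance $\rho$, in $C^1(S^n)$, of
$$\frac{\rho\,\chi_2(x)}{2h^2(1-h)^2}\;g\Big(\frac{x-e_1}\rho\Big).$$
Set $f_0=h+h^2(1-h)^2Q_\rho$. This is a polynomial on $S^n$, because $h$ is affine there. It agrees with $h$ to third order at $0$ and $\infty$, and
$$\nabla f_0=\nabla h+\tfrac12\chi_2\,\nabla g\Big(\frac{x-e_1}\rho\Big)+O(\rho|\nabla h|).$$
As $\nabla g\to0$ at infinity, there is $R$ independent of $\rho$ such that
\begin{equation}\label{mono}
x\cdot\nabla f_0\geq\tfrac12\,x\cdot\nabla h\quad\text{ outside }\;B_{R\rho}(e_1).
\end{equation}
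Let $F_\rho(x)=2\rho^{-1}f_0(e_1+\rho x)$. Since $\nabla h(e_1)=e_1/2$, we have $\nabla F_\rho\to\nabla F$ boundedly and locally uniformly as $\rho\to0$. Together with \eqref{mono}, this shows that for small $\rho$ the only critical points of $f_0$ are $0$ and $\infty$.

If $\xi\in\Sigma_{f_0}$, then $\Gamma_{x\cdot\nabla f_0}(\xi)\leq0$. Since $x\cdot\nabla f_0$ is uniformly bounded, \eqref{mono} gives
$$\int_{B_{1/2}(e_1)}U_\xi^{p+1}\leq C\int_{B_{R\rho}(e_1)}U_\xi^{p+1}.$$
The function $U_\xi$ is comparable to a constant on the ball around $e_1$ of radius $\frac12|\xi-(e_1,0)|$. It follows that $|\xi-(e_1,0)|\leq C\rho$. In other words, the rescaled sets $\Sigma_{F_\rho}$ are uniformly bounded.

By \eqref{ext}, $\nabla\Gamma_{F_\rho}\to\nabla\Gamma_F$ locally uniformly on the closed half-space, and smoothly in its interior. Hence the sets $\Sigma_{F_\rho}$ accumulate only on the set in \eqref{model}. Moreover $\nabla_z\Gamma_{F_\rho}(\cdot,\bar\mu)$ has a non-degenerate zero $z_\rho\to\bar z$. For small $\rho$ the lemma thus holds with $\xi_*=(e_1+\rho z_\rho,\rho\bar\mu)$. \qed

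\medskip

The recurring constants and functions are introduced in the following places.
$$
\begin{array}{c|c||c|c}
a,\ p,\ c_0&\text{Introduction}&B&\eqref{inter}\\ \hline
t_i&\eqref{family}&\vartheta,\ f&\eqref{theta},\ \text{Lemma }\ref{l:nondeg}\\ \hline
\Gamma_g&\eqref{Gamma}&b_i&\eqref{bi}\\ \hline
h,\ G,\ \phi&\eqref{defh}&\sigma_g,\ \Sigma_g&\text{Section }\ref{s:prel}
\end{array}
$$

\end{document}
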